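\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathcal X}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\ord}{ord}

\title[N\'eron models of curves]{N\'eron models of curves with arbitrary reduction\\ over bases of arbitrary dimension}
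\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth proper curve of positive genus over a dense open of a regular excellent scheme has a N\'eron model. There is no condition on the dimension of the base, on its residue characteristics, on the boundary or on the reduction of the curve. The same holds for punctured curves of non-positive Euler characteristic. In characteristic zero, we show that the normal excellent bases over which such a theorem holds are exactly the smooth-factorial ones. The proof combines the nefness of the cotangent lines on the moduli of stable curves with the derived direct summand theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{N\'eron models}
Let $U$ be a dense open of a scheme $S$ and $X$ a smooth $U$-scheme. Among the many smooth models of $X$ over $S$, there is at most one to which every map $Y_U\to X$, with $Y$ smooth over $S$, extends in exactly one way. This is the \emph{N\'eron model}. When it exists, every $U$-point of $X$ has a well-defined reduction at every point of $S$.

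Over a Dedekind base there are two basic existence theorems, and neither assumes anything about the reduction. N\'eron's theorem \cite{Ner} treats abelian varieties. The theorem of Liu and Tong \cite{LT} treats curves: the N\'eron model of a smooth proper curve of positive genus is the smooth locus of its minimal regular model. Both proofs rest on tools that are special to dimension one, namely the smoothening process and the theory of regular arithmetic surfaces. In this article we extend the second theorem to all regular excellent schemes.

\subsection{Models of curves}
Holmes \cite{Hol} showed that, over a base of dimension at least $2$, the Jacobian of a nodal curve has a separated N\'eron model only under a restrictive combinatorial condition. Orecchia \cite{Ore} gave a monodromy criterion for abelian schemes with semi-abelian reduction. Existence becomes much more common if non-separated algebraic spaces are allowed. Holmes, Molcho, Orecchia and Poiret \cite{HMOP} constructed such models for Jacobians of logarithmic curves over log regular bases. Poiret \cite{Poi22} did so for Jacobians of all nodal curves over excellent smooth-factorial bases. In another direction, Kim \cite{Kim} has constructed N\'eron models attached to Lagrangian fibrations.

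For the curves themselves, the closest earlier work is Poiret's thesis \cite{Poi20}. It constructs N\'eron models of nodal curves over regular excellent bases, under restrictions on the rational components of the fibres, and it studies tamely ramified base change. The model is obtained by gluing smooth loci of nodal models. For a general curve there is no nodal model to start from.

Our approach does not use a model of $X$ over $S$. The theorem of Liu and Tong provides a N\'eron model away from a closed subset of codimension $2$, and we extend it across that subset one section at a time. Suppose that $S$ is local, and let $\sigma$ be a section over an open $S^\circ$ whose complement has codimension at least $2$. The normal bundle of $\sigma$ extends to $S$ by factoriality. Extending the higher infinitesimal neighbourhoods of $\sigma$ meets a sequence of obstructions in $H^1(S^\circ,\O)$, and this group is non-zero as soon as $S$ is a surface. These obstructions do occur: for the section $(x:y)$ of $\P^1$ over the punctured plane, the first one is the class of $1/xy$, up to sign.

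The main point of the article is that all these obstructions vanish for curves of non-positive Euler characteristic. After an alteration of $S$, the curve marked by $\sigma$ has a stable model, whose cotangent line at $\sigma$ is nef. We deduce that the obstructions extend to the whole alteration. Bhatt's derived direct summand theorem \cite{Bha} then forces them to be zero.

\subsection{Notation}
We use the following conventions.
\begin{itemize}
\item Algebraic spaces are as in \cite{Stacks}; no separation axiom is implicit.
\item An open subscheme is \emph{big} if its complement has codimension at least $2$.
\item We write $S^{\le1}$ for the set of points of $S$ of codimension at most $1$. For $\xi\in S$ and an $S$-space $Y$, we put $Y_{(\xi)}=Y\times_S\spec\O_{S,\xi}$.
\item A line bundle on a proper $T$-scheme is \emph{nef} if it has non-negative degree on every integral curve contained in a geometric fibre over $T$.
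\end{itemize}

\subsection{Structure of the paper, main results}
A \emph{curve of type $(g,n)$} is the complement of a finite \'etale divisor of degree $n$ in a smooth proper curve of genus $g$. Section~\ref{sec:gen} contains the definitions and recalls the situation in codimension one. In Section~\ref{sec:alt}, we prove three lemmas about alterations. In Section~\ref{sec:sections}, we show that every section has a formal coordinate, and we algebraize it. In Section~\ref{sec:charts}, we turn the resulting deformations into charts and compare these charts with one another. In Section~\ref{sec:NM}, we glue them and obtain our main result.

\begin{thm}[\textit{cf.} Theorem~\ref{thm:main}]\label{thm:intro}
Let $S$ be a regular excellent scheme, $U\subset S$ a dense open and $X/U$ a curve of type $(g,n)$ with $2g-2+n\ge0$; for instance, a smooth proper curve of positive genus. Then $X$ has a N\'eron model over $S$, which is a smooth quasi-separated algebraic space.
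\end{thm}

The condition on $(g,n)$ only excludes forms of $\P^1$ and $\A^1$, for which the statement already fails over a discrete valuation ring. In genus one, the theorem removes the hypothesis of nodal reduction from the existence result of \cite{Poi22}. In higher genus, it is a statement about the curve and not about its Jacobian.

In characteristic zero we can say exactly which bases are allowed. The answer is the condition introduced in \cite{Poi22}: a scheme is \emph{smooth-factorial} if all smooth schemes over it are locally factorial.

\begin{thm}[\textit{cf.} Theorem~\ref{thm:criterion}]
A normal excellent $\Q$-scheme $S$ is smooth-factorial if and only if, for every smooth $S$-scheme $T$, every smooth proper curve of positive genus over a dense open of $T$ has a N\'eron model over $T$.
\end{thm}

This equivalence is false in characteristic $3$ (Example~\ref{ex:E8}). Thus some input beyond factoriality, such as the direct summand theorem, is really needed in Theorem~\ref{thm:intro}. The following concrete consequence is elementary when $6$ is invertible, and it fails for the factorial ring of Example~\ref{ex:E8}.

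\begin{cor}[\textit{cf.} Corollary~\ref{cor:Weierstrass}]
Let $R$ be a regular excellent local ring. Every elliptic curve over the fraction field of $R$ has a Weierstrass equation over $R$ that is minimal at all primes of height one.
\end{cor}

The models of Theorem~\ref{thm:intro} need not be separated or quasi-compact (Examples~\ref{ex:unit} and~\ref{ex:Frob}). We do not know whether they are quasi-compact when $S$ has characteristic zero and $2g-2+n>0$.

\section{Generalities about N\'eron models}\label{sec:gen}

\subsection{Definitions}

\begin{defi}[\textit{cf.} {\cite[Definition 2.2]{Poi22}}]
Let $S$ be a reduced scheme, $U\subset S$ a dense open and $X$ a smooth $U$-scheme. A \emph{N\'eron model} of $X$ is a smooth $S$-algebraic space $N$, with an identification $N_U=X$, such that
\[
\Hom_S(Y,N)\longrightarrow\Hom_U(Y_U,X)
\]
is bijective for every smooth $S$-algebraic space $Y$.
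\end{defi}

It is enough to test this on schemes $Y$. N\'eron models are unique, they commute with smooth base change and with localization, and their existence is local on $S$; see \cite[Section 2]{Poi22}.

\begin{defi}
A \emph{curve of type $(g,n)$} over $U$ is a scheme $X=\overline X\setminus D$. Here $\overline X\to U$ is smooth and proper, with geometrically connected fibres of dimension $1$ and genus $g$, and $D\subset\overline X$ is a closed subscheme, finite \'etale of degree $n$ over $U$.
\end{defi}

\begin{rem}
Over a discrete valuation ring with uniformizer $\varpi$, neither $\P^1$ nor $\A^1$ has a N\'eron model. Indeed, $z\mapsto\varpi z$ would extend to an automorphism fixing the zero section, and it would act on the conormal line of that section by the non-unit $\varpi$.
\end{rem}

\subsection{The bases}

\begin{defi}
A scheme is \emph{suitable} if it is excellent and is either regular or a smooth-factorial $\Q$-scheme.
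\end{defi}

Suitable schemes are smooth-factorial, hence normal. Their local rings are suitable, and so are the smooth schemes over them. We will use excellence through the finiteness of normalization and through \emph{Artin approximation}, in the following form \cite[Tag 07QZ]{Stacks}. Let $A$ be an excellent local ring. A system of polynomial equations over $A$ with a solution in $\widehat A$ has a solution over an \'etale neighbourhood of the closed point of $\spec A$.

\begin{lem}\label{lem:purity}
Let $S$ be a normal integral Noetherian scheme and $Y$ an integral smooth $S$-scheme.
\begin{enumerate}
\item We have $\O(Y)=\bigcap_{\xi\in S^{\le1}}\O(Y_{(\xi)})$.
\item Let $Z\subset Y$ be a closed subscheme, locally defined by one equation. If $Z_{(\xi)}$ is open in $Y_{(\xi)}$ for all $\xi\in S^{\le1}$, then $Z$ is empty or equal to $Y$.
\item A map of line bundles on $Y$ that is an isomorphism on $Y_{(\xi)}$ for all $\xi\in S^{\le1}$ is an isomorphism.
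\end{enumerate}
\end{lem}

\begin{proof}
By flatness, $Y^{\le1}$ maps into $S^{\le1}$. Since $Y$ is normal, this gives (1). In (2), if $Z$ is neither empty nor $Y$, it has a generic point of codimension $1$. This point lies in some $Y_{(\xi)}$, in which $Z_{(\xi)}$ is then not open. Finally, (3) is (2) applied to the zero scheme of the map.
\end{proof}

\begin{lem}\label{lem:ratsec}
Let $V$ be an integral smooth-factorial Noetherian scheme and $C/V$ a curve of type $(g,0)$ with $g\ge1$. Then every rational section of $C/V$ extends to $V$.
\end{lem}

\begin{proof}
The scheme $C$ is locally factorial, so the closure of the rational section is a Cartier divisor. Its class is a section of $\pic^1_{C/V}$. The Abel map $C\to\pic^1_{C/V}$ is a closed immersion, and our section factors through it generically, hence everywhere.
\end{proof}

\subsection{Models in codimension one}\label{sub:codim1}

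\begin{thm}[{\cite[Theorems 1.1 and 1.3]{LT}}]\label{thm:LT}
Let $O$ be an excellent discrete valuation ring and $X_K$ a smooth geometrically connected curve over its fraction field $K$. Suppose that $X_K$ is proper of positive genus, or is affine and not isomorphic to $\A^1_K$. Then $X_K$ has a N\'eron model over $O$, which is a separated scheme. In the proper case, it is the smooth locus of the minimal proper regular model.
\end{thm}

Let $S$ be integral and suitable, with function field $K$. Let $X$ be a curve of type $(g,n)$ over a dense open $U$, with $2g-2+n\ge0$. For $\xi\in S^{\le1}$, we define a smooth separated $\O_{S,\xi}$-scheme $N^\xi$ with generic fibre $X_K$, as follows.
\begin{itemize}
\item If $\xi\in U$, then $N^\xi=X_{(\xi)}$.
\item Otherwise, $N^\xi$ is the N\'eron model of $X_K$ over $\O_{S,\xi}$.
\end{itemize}
In both cases, a $U$-morphism $\phi\colon Y_U\to X$, with $Y$ smooth over $S$, induces a unique morphism $\phi^\xi\colon Y_{(\xi)}\to N^\xi$.

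\section{Alterations and positivity}\label{sec:alt}

In this section, $R$ is a normal excellent local domain, $T=\spec R$, and $T^\circ\subset T$ is a big open. We fix an \emph{alteration} $\pi\colon T'\to T$, by which we mean a projective, surjective, generically finite morphism with $T'$ normal and integral. We put $T'^\circ=\pi^{-1}(T^\circ)$. Note that $T'^\circ$ need not be big in $T'$.

\subsection{The negativity lemma}
The first lemma is standard over a field \cite[Lemma 3.39]{KM}. We include a proof that works in our setting.

\begin{lem}\label{lem:neg}
Let $B$ be a Cartier divisor on $T'$ such that $\O(-B)$ is nef. If $B$ is effective on $T'^\circ$, then $B$ is effective.
\end{lem}

\begin{proof}
The morphism $\pi$ is finite over every point of $T^{\le1}$. Hence, if a rational function on $T'$ is regular on $T'^\circ$, its characteristic polynomial has coefficients in $R$. As $T'$ is normal, such a function is regular on $T'$.

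Suppose first that $\O(-B)$ is ample, and choose $m>0$ such that $\O(-mB)$ is globally generated. Let $F$ be a prime divisor of $T'$. There is a rational function $f$ with $\divi f\ge mB$ and $\ord_Ff=m\ord_FB$. It is regular on $T'^\circ$, hence on $T'$, so $\ord_FB\ge0$.

In general, take an ample line bundle on $T'$. Its inverse has a non-zero global section, because $T$ is affine and $\pi$ is generically finite. So there is an effective Cartier divisor $G$ with $\O(-G)$ ample. For every $k>0$, the bundle $\O(-kB-G)$ is ample on the fibres of $\pi$, hence ample. By the first case $kB+G\ge0$, and we let $k$ tend to infinity.
\end{proof}

The next lemma is a variant of a vanishing lemma of Fujita \cite[Lemma 1-3-2]{KMM}.

\begin{lem}\label{lem:ext}
Let $\mathcal E$ be a vector bundle on $T'$ that is an iterated extension of trivial line bundles. Then every section of $\mathcal E$ over $T'^\circ$ extends to $T'$.
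\end{lem}

\begin{proof}
A non-zero section over $T'^\circ$ defines a map from $\mathcal E^\vee$ onto a fractional ideal $\mathfrak a$, and we must show that $\mathfrak a\subset\O_{T'}$. Since $T'$ is normal, we may replace it by the normalized blow-up of $\mathfrak a$. Then $\mathfrak a=\O(-B)$ for a Cartier divisor $B$, which is effective on $T'^\circ$.

On a curve in a geometric fibre of $\pi$, the line bundle $\O(-B)$ is a quotient of an iterated extension of trivial line bundles. It therefore receives a non-zero map from one of them, and its degree is non-negative. Lemma~\ref{lem:neg} gives $B\ge0$.
\end{proof}

\subsection{A vanishing lemma}

\begin{lem}\label{lem:van}
Suppose that $T$ is suitable. Let $o\in H^1(T^\circ,\O)$ be a class whose pull-back to $T'^\circ$ is the restriction of a class $o'\in H^1(T',\O)$. Then $o=0$.
\end{lem}

\begin{proof}
Suppose that $R$ is regular. By \cite[Theorem 1.2]{Bha}, for any proper surjective morphism $T'\to\spec R$, the map $R\to R\Gamma(T',\O)$ splits in the derived category of $R$. In other words, $\O_T\to R\pi_*\O_{T'}$ has a retraction. This gives a retraction $H^1(T'^\circ,\O)\to H^1(T^\circ,\O)$ of the pull-back map, compatible with a map $H^1(T',\O)\to H^1(T,\O)$. The last group is zero, so $o=0$.

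Suppose now that $T$ is a smooth-factorial $\Q$-scheme. Since $T$ is normal, restriction to a smaller big open is injective on $H^1(-,\O)$. We may thus assume that $\pi$ is finite and locally free over $T^\circ$, say of degree $d$.

The cocycle $\exp(to')$ defines compatible line bundles on the schemes $T'\otimes_RR[t]/(t^k)$. By Grothendieck's existence theorem \cite[5.1.4]{EGA3}, they come from a line bundle on $T'\otimes_RR[[t]]$. Its norm is a line bundle $\mathcal M$ on $T^\circ\otimes_RR[[t]]$, whose reduction modulo $t^2$ has cocycle $1+t\cdot d\,o$.

The map $R\to R[[t]]$ is regular, because $R$ is excellent. By Popescu's theorem \cite[Tag 07GC]{Stacks}, $R[[t]]$ is a filtered colimit of local rings of smooth $R$-algebras. These are unique factorization domains. The bundle $\mathcal M$ descends to an open subscheme of the spectrum of one of them, so it is trivial. Hence $d\,o=0$, and $o=0$.
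\end{proof}

\section{Sections of curves}\label{sec:sections}

\subsection{Comparison with the stable model}
We begin over a discrete valuation ring. The following lemma says that a residue disc of any smooth model is a subdisc of a residue disc of the stable model. The argument with the last exceptional curve is a classical one, familiar from extension theorems for stable curves; compare \cite{dJO,Moc}.

\begin{lem}\label{lem:Schwarz}
Let $O$ be a discrete valuation ring with fraction field $F$. Let $X_F=\overline X_F\setminus D$ be a curve of type $(g,n)$, where $D$ consists of rational points. Let $\X/O$ be a smooth separated model of $X_F$ with a section $\sigma$. Suppose that the $(n+1)$-pointed curve $(\overline X_F,D,\sigma_F)$ has a stable model $\mathcal C$ over $O$.

Let $t$ and $u$ be local equations for the closure of $\sigma_F$ in $\X$ and in $\mathcal C$, respectively, and define $c\in F^\times$ by $du=c\,dt$ at $\sigma_F$. Then $c\in O$, and $O[[u/c]]=O[[t]]$ inside $\widehat\O_{X_F,\sigma_F}$.
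\end{lem}

\begin{proof}
The conclusion can be checked after an extension of discrete valuation rings. We may therefore assume that $O$ is complete with algebraically closed residue field. Let $\varpi$ be a uniformizer and $z$ the closed point of $\sigma$. The ring $A=\O_{\X,z}$ is regular, with parameters $\varpi,t$.

We claim that the rational map $\spec A\dashrightarrow\mathcal C$ is a morphism. If it is not, resolve it by a sequence of blow-ups of closed points of minimal length, and let $E\simeq\P^1$ be the last exceptional curve. By minimality, $E$ maps onto a component $C$ of the special fibre of $\mathcal C$. The total transform $\Delta$ of $\{\varpi t=0\}$ has normal crossings at every stage, so $E$ meets the other components of $\Delta$ in at most two points. Let $e$ be any other closed point of $E$. Near $e$, the complement of $E$ maps into $X_F\setminus\sigma_F$. We check that the image of $e$ is not a special point of $C$.
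\begin{itemize}
\item Suppose that $e$ maps to a marked point. An equation of the marked section then vanishes at $e$, but nowhere off $E$. So it vanishes along $E$, and $E$ is contracted.
\item Suppose that $e$ maps to a node, \'etale-locally $vw=\varpi^m$. Then $v$ and $w$ vanish at $e$, but nowhere off $E$. So both vanish along $E$, and again $E$ is contracted.
\end{itemize}
Thus the normalization of $C$ is rational and has at most two special points. This contradicts stability and proves the claim.

It follows that $u\in A$. On the generic fibre of $\spec A$, the function $u$ vanishes only at $\sigma_F$, and to order one. Hence $u=\varpi^kt\varepsilon$ with $k\ge0$ and $\varepsilon\in A^\times$, which gives both assertions.
\end{proof}

\subsection{Formal coordinates}\label{sub:formal}
For the rest of this section, we fix the following data:
\begin{itemize}
\item a suitable local scheme $T=\spec R$ with function field $L$, and dense opens $U\subset T^\circ\subset T$ with $T^\circ$ big;
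\item a curve $X=\overline X\setminus D$ of type $(g,n)$ over $U$, with $2g-2+n\ge0$;
\item a smooth separated $T^\circ$-scheme $\X$ of finite type with $\X_U=X$, and a section $\sigma\colon T^\circ\to\X$.
\end{itemize}
Let $\I$ be the ideal of $\sigma$, and let $\mathcal A=\varprojlim\O_\X/\I^k$, seen as a sheaf of algebras on $T^\circ$. Since $R$ is factorial, the line bundle $\I/\I^2=\sigma^*\Omega_{\X/T^\circ}$ has a generator $e$, which we fix.

\begin{prop}\label{prop:formal}
There is a section $t\in\Gamma(T^\circ,\I\mathcal A)$ that reduces to $e$. In particular, $\mathcal A=\O_{T^\circ}[[t]]$. Moreover, the expansion of every $f\in\O_{X_L,\sigma}$ in $L[[t]]$ lies in the subring $R[[t]]_{(t)}$.
\end{prop}

\begin{proof}
\emph{Step 1: a stable model.}
The stack $\overline{\mathcal M}_{g,n+1}$ is a proper Deligne--Mumford stack over $\mathbb Z$ \cite{Knu}, so some projective scheme $M$ surjects onto it \cite[16.6.1]{LMB}. Choose a finite extension $L'/L$ that splits $D$ and over which the moduli point of $(\overline X,D,\sigma)$ lifts to $M$. Let $T'$ be the normalization in $L'$ of the closure of this lift in $T\times M$. Then $\pi\colon T'\to T$ is an alteration, and our pointed curve extends to a stable pointed curve $\mathcal C/T'$. Let $\sigma'$ be its last marked section, and put $\lambda=\sigma'^*\omega_{\mathcal C/T'}$.

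The line bundle $\lambda$ is nef, because the cotangent line at the last marking is nef on $\overline{\mathcal M}_{g,n+1}$ over any field. For $2g-2+n>0$, this line is the log dualizing sheaf of the universal curve over $\overline{\mathcal M}_{g,n}$, which is nef by \cite[Theorem 0.4]{Kee}. On $\overline{\mathcal M}_{0,3}$ it is trivial, and on $\overline{\mathcal M}_{1,1}$ it is the Hodge bundle, which has positive degree.

\smallskip
\emph{Step 2: extending $\mathcal A$ over $T'$.}
View $e$ as a rational section of $\lambda$, and put $B=-\divi e$, so that $\O(-B)\simeq\lambda$. Locally on $T'$, choose an equation $u$ for $\sigma'$ and write $du=c\,e$. Then $c$ is a local equation for $B$. Applying Lemma~\ref{lem:Schwarz} at the points of codimension one of $T'^\circ=\pi^{-1}(T^\circ)$, we see that $B$ is effective on $T'^\circ$. By Lemma~\ref{lem:neg}, \emph{$c$ is a regular function everywhere on $T'$}.

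Consider the sheaf of algebras given locally by $\mathcal B=\O_{T'}[[u/c]]$, with its ideal $\J=(u/c)$. It does not depend on $u$. Indeed, another equation is of the form $u_1=a_1u+a_2u^2+\cdots$ with $a_1$ a unit. We then have $c_1=a_1c$ and
\[
\frac{u_1}{c_1}=\frac uc+\frac{a_2c}{a_1}\Big(\frac uc\Big)^2+\frac{a_3c^2}{a_1}\Big(\frac uc\Big)^3+\cdots,
\]
and the coefficients are regular because $c$ is. So $\mathcal B$ is defined on all of $T'$. It contains the completion $\O_{T'}[[u]]$ of $\mathcal C$ along $\sigma'$, and each $\J^k/\J^{k+1}$ is trivial, with generator $e^k$.

Over $T'^\circ$, the vector bundles $\mathcal B/\J^k$ and $\pi^*(\O_\X/\I^k)$ have the same generic fibre. They agree in codimension one by Lemma~\ref{lem:Schwarz}. As $T'$ is normal, they are equal.

\smallskip
\emph{Step 3: the obstructions vanish.}
We construct compatible sections $t_k\in\Gamma(T^\circ,\I/\I^k)$, starting from $t_2=e$. Suppose that $t_k$ is given. The obstruction to lifting it to $\I/\I^{k+1}$ is a class
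\[
o\in H^1(T^\circ,\I^k/\I^{k+1})=H^1(T^\circ,\O).
\]
By Step 2, $\pi^*t_k$ is a section of $\J/\J^k$ over $T'^\circ$. This bundle is an iterated extension of trivial line bundles, so $\pi^*t_k$ extends to $T'$ by Lemma~\ref{lem:ext}. The obstruction to lifting this extension to $\J/\J^{k+1}$ is a class in $H^1(T',\O)$ that restricts to $\pi^*o$. By Lemma~\ref{lem:van}, we have $o=0$, so $t_{k+1}$ exists.

Put $t=\varprojlim t_k$. Then $\mathcal A=\O_{T^\circ}[[t]]$. Since every $\pi^*t_k$ extends to $T'$, we also have $\mathcal B=\O_{T'}[[t]]$.

\smallskip
\emph{Step 4: denominators.}
The inclusion $\O_{T'}[[u]]\subset\mathcal B$ gives compatible $T'$-morphisms $T'\otimes_RR[t]/(t^k)\to\mathcal C$. As $T'$ is proper over $R$, they come from a morphism $T'\otimes_RR[[t]]\to\mathcal C$, by \cite[5.4.1]{EGA3}.

Put $\Lambda=R[[t]]_{(t)}$. This is an $L$-algebra, so $T'\otimes_R\Lambda=\spec(L'\otimes_L\Lambda)$, a local scheme whose closed point maps to $\sigma_{L'}$. Therefore, the expansion of $f\in\O_{X_L,\sigma}$ lies in $L'\otimes_L\Lambda$. It also lies in $L[[t]]$. Using an $L$-basis of $L'$ that contains $1$, we conclude that it lies in $\Lambda$.
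\end{proof}

\subsection{Algebraization}

\begin{prop}\label{prop:alg}
There are an integral affine \'etale neighbourhood $V\to\A^1_T=\spec R[t]$ of the point $(\m_R,t)$ and a $U$-morphism $\psi\colon V_U\to X$ with the following property. Along the locus $\{t=0\}$ of $V_U$, the map $\psi$ agrees with $\sigma$, and $\psi^*e=dt$.
\end{prop}

\begin{proof}
Let $\gamma\colon\spec L[[t]]\to X_L$ be the morphism given by Proposition~\ref{prop:formal}. We first find an immersion $X_L\subset\P^r_L$ in which
\[
\gamma=(a_0:\dots:a_r),\qquad a_i\in R[[t]]\text{ not all divisible by }t.
\]

If $n=0$, any closed immersion will do, by the last assertion of Proposition~\ref{prop:formal}.

If $n>0$, then $X$ is affine over the quasi-affine scheme $U$. So there are functions $f_1,\dots,f_r$ on $X$ defining a closed immersion $X\subset\A^r_U$. Their poles on $\X$ lie over the finitely many points of codimension one of $T$ outside $U$. Since $R$ is factorial, there is an $h\in R$, invertible on $U$, such that all the $hf_i$ are regular on $\X$. We take $a_0=h$, and we take for $a_i$ the image of $hf_i$ in $\Gamma(T^\circ,\mathcal A)=R[[t]]$.

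In both cases, write $a_i=p_i+t^2b_i$, with $p_i\in R[t]$ of degree at most $1$ and $b_i\in R[[t]]$. Choose homogeneous equations $G_j$, with coefficients in $R$, for the closure of $X_L$ in $\P^r_L$. The $b_i$ solve the system
\[
G_j(p_0+t^2b_0,\dots,p_r+t^2b_r)=0,
\]
to which we add the equation $b_0=0$ when $n>0$. By Artin approximation, this system has a solution on an \'etale neighbourhood $V$ of $(\m_R,t)$, which we may take affine and integral. The solution defines a rational map $\psi\colon V\dashrightarrow\overline X_L$. It agrees with $\gamma$ modulo $t^2$ at the generic points of $\{t=0\}$.

It remains to see that $\psi$ is a morphism $V_U\to X$. For $n=0$, this is Lemma~\ref{lem:ratsec}. For $n>0$, the only denominator is $h$, so $\psi$ is a morphism $V_U\to\A^r_U$. It lands in the closed subscheme $X$ because it does so generically.
\end{proof}

\section{Relating different charts}\label{sec:charts}

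In this section, $S$ is affine, integral and suitable, $U\subset S$ is a dense open, and $X/U$ is a curve of type $(g,n)$ with $2g-2+n\ge0$. We use the notation of Subsection~\ref{sub:codim1}. Products without a subscript are taken over $S$.

\subsection{Existence of charts}

\begin{defi}
A \emph{chart} $(W/Y,\psi)$ consists of a smooth morphism $W\to Y$ of relative dimension $1$ between smooth affine $S$-schemes, together with a $U$-morphism $\psi\colon W_U\to X$, such that
\[
(\psi^\xi,\mathrm{pr})\colon W_{(\xi)}\longrightarrow N^\xi\times Y_{(\xi)}
\]
is \'etale for all $\xi\in S^{\le1}$.
\end{defi}

For a chart, the morphism $W_U\to X\times Y$ is \'etale, by Lemma~\ref{lem:purity}(3) applied to $\psi^*\Omega_{X/U}\to\Omega_{W_U/Y_U}$.

\begin{prop}\label{prop:charts}
Let $Y$ be a smooth $S$-scheme, $\phi\colon Y_U\to X$ a $U$-morphism and $y\in Y$. There are an \'etale neighbourhood $Y_1$ of $y$, a chart $(W/Y_1,\psi)$ and a section $s\colon Y_1\to W$ such that $\psi\circ s=\phi$ over $U$.
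\end{prop}

\begin{proof}
Put $T=\spec\O_{Y,y}$. Only finitely many points $\eta\in T^{\le1}$ lie outside $T_U$, and each lies over some $\xi\in S^{\le1}\setminus U$. The base change of $N^\xi$ to $\O_{T,\eta}$ is smooth and separated, and $\phi^\xi$ gives a section of it. Take a quasi-compact open of this scheme containing the generic fibre and the section, and spread it out to a neighbourhood of $\eta$. If these neighbourhoods are small enough, the resulting schemes glue with $X\times_UT_U$. We obtain a model $\X$ over a big open $T^\circ\subset T$, with a section $\sigma$ extending $\phi$, as in Subsection~\ref{sub:formal}.

Apply Proposition~\ref{prop:alg}, and spread $V$ and $\psi$ out over a neighbourhood of $y$. The locus $\{t=0\}$ gives an \'etale neighbourhood $(Y_1,y_1)$ of $y$. After base change to $Y_1$, we have a smooth relative curve $W/Y_1$ with a section $s$, and a morphism $\psi\colon W_U\to X$ with $\psi\circ s=\phi$. We may assume that $Y_1$ and $W$ are integral.

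For $\xi\in S^{\le1}$, consider the map of line bundles on $W_{(\xi)}$
\[
\delta^\xi\colon(\psi^\xi)^*\Omega_{N^\xi/\O_{S,\xi}}\longrightarrow\Omega_{W/Y_1}.
\]
These maps agree on the generic fibre over $S$, where they are non-zero. Over $U$ they come from a single map of line bundles on $W_U$. Their zero divisors are therefore the restrictions of one effective Weil divisor $H$ on $W$. Since $W$ is locally factorial, $H$ is Cartier.

Along $s$, the map $\delta^\xi$ sends the generator $e$ to the generator $dt$. So the locally principal subscheme $s^{-1}(H)$ contains no point of codimension at most $1$ of $\spec\O_{Y_1,y_1}$. By Krull's principal ideal theorem, $s(y_1)\notin H$. We conclude by shrinking $Y_1$ and $W$ to affine opens, with $W$ disjoint from $H$.
\end{proof}

\subsection{Fibre products of charts}
We now construct what will be the fibre product, over the N\'eron model, of a chart and an arbitrary smooth scheme. As in \cite[Section 2]{Poi22}, it is obtained as the \'etale locus of a closure.

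\begin{prop}\label{prop:fibre}
Let $(W/Y,\psi)$ be a chart, $Z$ a smooth affine $S$-scheme and $\phi\colon Z_U\to X$ a $U$-morphism. There is a monomorphism of finite type $E\to W\times Z$ such that:
\begin{enumerate}
\item $E$ is \'etale over $Y\times Z$;
\item for every smooth $S$-scheme $Q$, an $S$-morphism $(\alpha,\beta)\colon Q\to W\times Z$ factors through $E$ if and only if $\psi\circ\alpha=\phi\circ\beta$ on $Q_U$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $P=Y\times Z$, so that $W\times Z$ is a smooth affine relative curve over $P$. The locus $\Gamma_U\subset(W\times Z)_U$ where $\psi=\phi$ is closed. It is \'etale over $P_U$, because $W_U\to X\times Y$ is \'etale. Let $\Gamma$ be its scheme-theoretic closure in $W\times Z$. The normalization $\Gamma^\nu\to\Gamma$ is finite, and it is an isomorphism over $U$. We define $E$ as the \'etale locus of $\Gamma^\nu\to P$. It is separated, of finite type, and $E_U=\Gamma_U$. This gives (1) and the ``only if'' part of (2).

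\smallskip
\emph{Step 1: reduction to a section.}
Let $\tau=(\alpha,\beta)\colon Q\to W\times Z$ send $Q_U$ into $\Gamma_U$. Then $\tau$ factors through $\Gamma$. It lifts uniquely to $\Gamma^\nu$, since $Q$ is normal and $\Gamma^\nu\to\Gamma$ is finite. We must show that the lift sends a given point $q\in Q$ into $E$.

We may assume that $Q=\spec A$ is affine and integral. The formation of $\Gamma$, $\Gamma^\nu$ and $E$ commutes with smooth base change on $Z$, so we may replace $Z$ by $Z\times Q$. The induced map $j\colon Q\to P$ is then a section of a smooth morphism $P\to Q$. After shrinking $Q$, and working in an affine open of $P$, we may assume that $j$ is cut out by \'etale coordinates $x_1,\dots,x_m$ over $Q$. The completion of $P$ along $j$ has ring $A[[x]]=A[[x_1,\dots,x_m]]$. Let $w_1,\dots,w_l$ generate the coordinate ring of $W\times Z$ over that of $P$.

\smallskip
\emph{Step 2: a formal section of $\Gamma$.}
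For $\xi\in S^{\le1}$, the morphism
\[
(W\times Z)_{(\xi)}\longrightarrow N^\xi\times P_{(\xi)}
\]
is \'etale. The map $\phi^\xi$ defines a section of $N^\xi\times P_{(\xi)}\to P_{(\xi)}$. As $N^\xi$ is separated, $\tau$ lifts the restriction of this section to $Q_{(\xi)}$. By \'etaleness, $\tau$ extends uniquely to a lift over each infinitesimal neighbourhood of $j$.

These lifts send each $w_i$ to a power series in $x$ with coefficients in $\O(Q_{(\xi)})$. By uniqueness at the generic point of $S$, this series does not depend on $\xi$. By Lemma~\ref{lem:purity}(1), it lies in $A[[x]]$. The series satisfy the equations of $\Gamma$, because they do so over the generic point of $S$. We have thus obtained a $P$-morphism $\spec A[[x]]\to\Gamma$ extending $\tau$.

\smallskip
\emph{Step 3: an \'etale-local section of $\Gamma$.}
Write the above solution as $w_i=\tau^*w_i+\sum_kx_kb_{ik}$, and apply Artin approximation over $\O_{P,j(q)}$ to the unknowns $b_{ik}$. We get a connected affine \'etale neighbourhood $P_1$ of $j(q)$ and a $P$-morphism $P_1\to\Gamma$ that agrees with $\tau$ on $Q\times_PP_1$. It lifts to $\Gamma^\nu$, and by uniqueness this lift extends that of $\tau$.

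The resulting section of $\Gamma^\nu\times_PP_1\to P_1$ is a closed immersion, and over $U$ it is also an open immersion. Its image is therefore an irreducible component of the normal scheme $\Gamma^\nu\times_PP_1$, hence is open. So $\Gamma^\nu\to P$ is \'etale along this section, and $q$ maps into $E$. This proves (2).

\smallskip
\emph{Step 4: $E\to W\times Z$ is a monomorphism.}
Let $C$ be a connected component of $E\times_PE$. It is smooth over $S$, and it has two $P$-morphisms to $W\times Z$. As $W\times Z$ is a smooth separated curve over $P$, their equalizer is closed and locally defined by one equation.

Over $\xi\in S^{\le1}$, the two morphisms become equal after composition with the \'etale map to $N^\xi\times P_{(\xi)}$. So the equalizer is open in $C_{(\xi)}$. By Lemma~\ref{lem:purity}(2), it is empty or equal to $C$. In the second case, the two projections $C\to E$ agree over $U$, and hence everywhere, since $E$ is separated. Thus $E\times_{W\times Z}E$ is the diagonal.
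\end{proof}

\section{N\'eron models of curves}\label{sec:NM}

\subsection{Construction of the N\'eron model}

\begin{thm}\label{thm:main}
Let $S$ be an excellent scheme that is either regular or a smooth-factorial $\Q$-scheme. Let $U\subset S$ be a dense open and $X/U$ a curve of type $(g,n)$ with $2g-2+n\ge0$. Then:
\begin{enumerate}
\item The curve $X$ has a N\'eron model $N$ over $S$, and $N\to S$ is quasi-separated.
\item For every $\xi\in S^{\le1}$, we have $N_{(\xi)}=N^\xi$.
\item Let $\X/S$ be a smooth separated model of $X$ such that $\X_{(\xi)}\to N^\xi$ is \'etale for all $\xi\in S^{\le1}$. Then $\X\to N$ is an open immersion.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $S$ is affine and integral. Choose representatives $(W_i/Y_i,\psi_i)$ for the isomorphism classes of charts. Put $\mathcal W=\coprod W_i$, and let $\psi\colon\mathcal W_U\to X$ be given by the $\psi_i$. Proposition~\ref{prop:fibre}, applied to the chart $W_i$ and to the map $\psi_j$, gives a monomorphism $E_{ij}\to W_i\times W_j$ with $E_{ij}$ smooth over $W_j$. Put $\mathcal R=\coprod E_{ij}$.

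For every smooth $S$-scheme $Q$, we have
\begin{equation}\label{eq:rel}
\mathcal R(Q)=\{(\alpha,\beta)\in\mathcal W(Q)^2:\ \psi\circ\alpha=\psi\circ\beta\text{ on }Q_U\},
\end{equation}
which is an equivalence relation. Taking $Q=\mathcal W$ and $Q=\mathcal R$, we see that $\mathcal R$ is reflexive and symmetric. In particular, both projections $\mathcal R\to\mathcal W$ are smooth. We may then take $Q=\mathcal R\times_{\mathcal W}\mathcal R$, and we see that $\mathcal R$ is transitive.

The quotient of a scheme by a flat equivalence relation locally of finite presentation is an algebraic space \cite[Tag 04S6]{Stacks}. So $N=\mathcal W/\mathcal R$ is an algebraic space, and $\mathcal W\to N$ is smooth and surjective. It follows that $N$ is smooth over $S$. It is quasi-separated because each $E_{ij}\to W_i\times W_j$ is of finite type.

The map $\psi$ descends to a morphism $N_U\to X$. For a smooth $S$-scheme $Y$, consider the induced map
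\[
\Hom_S(Y,N)\longrightarrow\Hom_U(Y_U,X).
\]
Both sides are \'etale sheaves in $Y$. Morphisms to $N$ lift \'etale-locally to $\mathcal W$, so the map is injective by \eqref{eq:rel}. It is \'etale-locally surjective by Proposition~\ref{prop:charts}. Hence it is bijective. In particular, the smooth $U$-spaces $N_U$ and $X$ have the same points with values in smooth $U$-schemes, so $N_U\to X$ is an isomorphism. This proves (1).

Part (2) holds because N\'eron models are unique and commute with localization. In (3), the morphism $\X\to N$ is \'etale by (2) and Lemma~\ref{lem:purity}(3). Its diagonal is open, and it is closed since $\X$ is separated. It is also dense, as it contains the part of $\X\times_N\X$ over $U$. So $\X\to N$ is an \'etale monomorphism, that is, an open immersion.
\end{proof}

\begin{rem}
Suppose that $n=0$. Part (3) applies to the smooth locus of any proper model of $X$ whose localizations in codimension one are minimal regular models. Thus $N$ contains all these smooth loci as open subspaces.
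\end{rem}

The theorem gives a form of Hensel's lemma for the points of $X$ itself. No model of $X$ is assumed, and the points may have indeterminacies along the boundary.

\begin{cor}
In the setting of Theorem~\ref{thm:main}, suppose that $S=\spec R$ is henselian local, with residue field $k$. Then the reduction map $X(U)\to N(k)$ is surjective, and a local coordinate on $N$ identifies each of its fibres with $\m_R$.
\end{cor}

\begin{proof}
We have $X(U)=N(R)$. Since $N$ is quasi-separated, a $k$-point of $N$ lifts to a $k$-point of a scheme \'etale over $N$. We may take this scheme to be \'etale over $\A^1_R$, with the point lying over the origin. The claim now follows from Hensel's lemma.
\end{proof}

\subsection{Minimal Weierstrass equations}

\begin{cor}\label{cor:Weierstrass}
Let $R$ be a normal Noetherian local domain and $X$ an elliptic curve over a dense open of $\spec R$. If $X$ has a N\'eron model over $R$, then it has a Weierstrass equation over $R$ that is minimal at every prime of height one. This is always the case when $\spec R$ is suitable.
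\end{cor}

\begin{proof}
The N\'eron model is smooth of relative dimension $1$ and $R$ is local, so its completion along the origin has ring $R[[t]]$. For a prime $\eta$ of height one, let $x_\eta,y_\eta$ be the coordinates of a minimal equation over $R_\eta$. The smooth locus of this equation is the identity component of the N\'eron model over $R_\eta$. Hence
\[
x_\eta\in t^{-2}R_\eta[[t]]^\times,\qquad y_\eta\in t^{-3}R_\eta[[t]]^\times.
\]
By an invertible change of Weierstrass coordinates over $R_\eta$, we can arrange that both leading coefficients are $1$, that $x_\eta$ has no constant term, and that $y_\eta$ has no terms of degree $-2$ or $0$. By Riemann--Roch, these conditions determine $x_\eta$ and $y_\eta$ as rational functions on $X$. So the equation does not depend on $\eta$, and its coefficients lie in $\bigcap_\eta R_\eta=R$. The last assertion follows from Theorem~\ref{thm:main}.
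\end{proof}

\subsection{A criterion on the base}

\begin{thm}\label{thm:criterion}
Let $S$ be a normal excellent $\Q$-scheme. The following are equivalent:
\begin{enumerate}
\item $S$ is smooth-factorial.
\item For every smooth $S$-scheme $T$, every curve of type $(g,n)$ with $2g-2+n\ge0$ over a dense open of $T$ has a N\'eron model over $T$.
\item For every smooth $S$-scheme $T$, every elliptic curve over a dense open of $T$ has a N\'eron model over $T$.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem~\ref{thm:main} shows that (1) implies (2), which implies (3). Assume (3). Let $T$ be an integral affine smooth $S$-scheme and $F$ a prime divisor on $T$. We must show that $F$ is Cartier.

Choose a rational function $a_4$ such that $\divi a_4+4F$ is effective and non-zero. By approximation, choose $a_6$ such that $\divi a_6+6F$ is effective and has no component in common with the first divisor. Along a component of the first divisor, $a_4^3$ and $a_6^2$ have different orders. So $y^2=x^3+a_4x+a_6$ defines an elliptic curve over a dense open of $T$. Let $N$ be its N\'eron model, with zero section $\epsilon$.

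Let $\eta$ be a point of codimension one, and let $f$ be an equation for $F$ at $\eta$. The Weierstrass equation with coefficients $(f^4a_4,f^6a_6)$ is integral at $\eta$. It is minimal there, since one of these coefficients is a unit. Hence $f^{-1}dx/y$ generates $\epsilon^*\Omega_{N/T}$ at $\eta$. Therefore, the divisor of the rational section $dx/y$ of the line bundle $\epsilon^*\Omega_{N/T}$ is $F$, and $F$ is Cartier.
\end{proof}

\begin{ex}\label{ex:E8}
The implication from (1) to (3) fails in characteristic $3$. Let $k$ be algebraically closed of characteristic $3$, and let $R$ be the local ring at the origin of
\[
k[a,b,c]/(c^2+a^3+b^5).
\]
This is a rational double point of type $E_8$.

We first check that $R$ is smooth-factorial. Let $A$ be a local ring of a smooth $R$-scheme, at a point over the origin. The base change to $A$ of the minimal resolution of $\spec R$ is regular, has fibres of dimension at most $1$ and has $H^1(\O)=0$. By \cite[Theorem 12.1]{Lip}, a line bundle on it of degree $0$ on the eight curves of the closed fibre is trivial. Since the $E_8$ lattice is unimodular, the exceptional divisors generate the Picard group. So $A$ is factorial.

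Now put $r=c/ab$, so that $r^3=-c/b^3-cb^2/a^3$. The substitution $x=x_1+r$ transforms the first of the following equations into the second:
\[
y^2=x^3+ax+\frac{cb^2}{a^3},\qquad y^2=x_1^3+ax_1+\frac cb-\frac c{b^3}.
\]
They define an elliptic curve over $\{a\ne0\}$. Both have discriminant $-a^3$, and $a$ is prime in $R$. Hence the first equation is minimal at all primes of height one of $R[1/a]$, and the second at all those of $R[1/b]$.

Suppose that there is an equation over $R$ that is minimal at all primes of height one. Comparing its first coordinate with $x$ and with $x_1$ gives $r\in R[1/a]+R[1/b]$. Since $(a,b)$ is a regular sequence, this means that $c\in(a,b)$, which is false. By Corollary~\ref{cor:Weierstrass}, this elliptic curve has no N\'eron model over $R$.
\end{ex}

\subsection{Separatedness and quasi-compactness}
We end with two examples showing that neither property can be added to Theorem~\ref{thm:main}.

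\begin{ex}\label{ex:unit}
Let $S=\spec\mathbb C[x,y]$, let $U=\{xy(x+y)\ne0\}$, and let $X$ be $\P^1_U\setminus\{0,1,\infty\}$, with coordinate $z$. The point $z=x/(x+y)$ of $X(U)$ does not extend to a section of $\P^1_S$. It extends to a section of $N$ through the chart
\[
z=\frac{x(1+yt)}{x+y},\qquad 1-z=\frac{y(1-xt)}{x+y},
\]
defined on the open $\{(1+yt)(1-xt)\ne0\}$ of $\A^1_S$.

This section and the section $z=y/(x+y)$ agree on the line $\{x=y\}$ away from the origin. They differ at the origin. Indeed, near any point of $N$ over the origin, the order of $z$ along $\{x=0\}$ is well defined, and it equals $1$ for the first section and $0$ for the second. So $N$ is not separated.
\end{ex}

\begin{ex}\label{ex:Frob}
Let $p$ be an odd prime and $f\in\mathbb F_p[x,y]$ a square-free form of degree $2g+2$, with $g\ge2$. Over the open $U=\{f\ne0\}$ of $S=\A^2_{\mathbb F_p}$, consider the hyperelliptic curve
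\[
X\colon\quad f(x,y)\,w^2=f(u,v).
\]
For every power $q$ of $p$, it has the $U$-point $(u,v,w)=(x^q,y^q,f^{(q-1)/2})$.

Suppose that $N$ is quasi-compact. Since $N$ is regular, it then has a finite \'etale covering family of affine schemes, on each of which the map $(u:v)$ is given by two functions with no common zero over $U$. There is thus an integer $m$ such that $f^m$ lies in the ideal generated by each of these pairs. Pull this back along the above sections, over the strict henselization of $S$ at the origin. Since $x^q$ and $y^q$ are coprime, we get $f^m\in(x^q,y^q)$ for all $q$, which is absurd. So $N$ is not quasi-compact.
\end{ex}

\end{document}
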